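\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Coxeter groups of rational dimension two]{Coxeter groups of rational dimension two and real moment-angle complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F55, 20J06, 55M10; Secondary 05E45, 13F55, 20F70, 57S12}
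\keywords{Coxeter groups, cohomological dimension, boundaries of groups, real moment-angle complexes, equations over groups, monomial ideals}

\begin{document}

\begin{abstract}
We prove that a finitely generated Coxeter group of rational cohomological dimension two has virtual cohomological dimension at most three. A Coxeter group boundary of rational dimension one therefore has covering dimension at most two, which answers a question of Dranishnikov in the negative. The underlying result concerns an arbitrary real moment-angle complex: if its homology groups above degree two are finite, then they are zero. The torsion is controlled by a degree argument for equations in the unitary group~$U(2)$. We also deduce that a quotient of a polynomial ring by a monomial ideal which has projective dimension three in characteristic zero has projective dimension at most four in every characteristic.
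\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a Coxeter group with standard generators $s_1,\ldots,s_m$. Its \emph{nerve} is the simplicial complex $K$ on $[m]=\{1,\ldots,m\}$ whose simplices index the sets of generators that generate finite subgroups. The group $W$ acts properly and cocompactly on a CAT(0) space, the Davis complex, whose boundary at infinity is denoted by~$\partial W$. For $R=\ZZ$ or~$\QQ$, we write $\vcd_R W$ for the cohomological dimension over $R$ of a torsion-free subgroup of finite index in~$W$, omitting the subscript when $R=\ZZ$. The covering dimension of $\partial W$ is $\vcd W-1$, and its rational cohomological dimension $\dim_\QQ\partial W$ is $\vcd_\QQ W-1$.

If $\vcd_\QQ W\leqslant1$, then $W$ is virtually free~\cite{dunw79} and the two dimensions agree. In the next case they can differ. Bestvina and Mess~\cite{be-me91,best93} found a Coxeter group with $\vcd_\QQ W=2$ and $\vcd W=3$. Further examples were given by Dicks and Leary~\cite{di-le98}, and Dranishnikov~\cite{dran97,dran99} realised the Pontryagin surfaces, which have dimension $2$ and rational dimension~$1$, as boundaries of Coxeter groups.

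A compact metric space of rational dimension $1$ can have arbitrarily large dimension, and this remains true for Markov compacta~\cite{dran07}, which are modelled on the self-similarity of group boundaries. Dranishnikov asked whether the same happens for Coxeter groups: given~$n$, is there a Coxeter group whose boundary has dimension $n$ and rational dimension~$1$? The question is recorded in the problem list~\cite{kapo07}. The examples above settle $n=2$, and we know of no earlier upper bound on~$n$. We show that those examples are already extremal.

\begin{theorem}\label{mainthm}
Let $W$ be a finitely generated Coxeter group. If $\vcd_\QQ W\leqslant2$, then $\vcd W\leqslant3$. A Coxeter group with
\[
  \dim_\QQ\partial W=1\quad\text{and}\quad\dim\partial W=n
\]
exists if and only if $n=1$ or $n=2$.
\end{theorem}

This follows from Theorem~\ref{thm:coxeter} and Example~\ref{ex:sharp}. Our proof has a parallel in the argument by which Grbi\'c, Ilyasova, Panov and Simmons~\cite[Theorem~3.2]{g-i-p-s} determined when the commutator subgroup $RC'_K$ of a right-angled Coxeter group is a one-relator group. They use the algebraic hypothesis to replace the real moment-angle complex $\R_K$ by a $2$-complex, and then read off the consequences for all full subcomplexes of $K$ from the decomposition of~$H_*(\R_K)$. One of their conclusions is that $H_k(\R_K)=0$ for $k\geqslant3$. We reach this conclusion, using the same decomposition, from a purely rational hypothesis. Theorem~\ref{thm:rk} states that, for every simplicial complex~$K$,
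\begin{equation}\label{star}
  H_k(\R_K;\QQ)=0\ \text{ for all }k\geqslant3
  \quad\Longrightarrow\quad
  H_k(\R_K;\ZZ)=0\ \text{ for all }k\geqslant3. \tag{$\ast$}
\end{equation}

In~\cite{g-i-p-s} the $2$-complex comes from the Lyndon Identity Theorem. Ours comes from a construction of Bestvina~\cite{best93}, which presents $K$ as the nerve of a family of rationally acyclic subcomplexes of a rationally acyclic $2$-complex. This is only a rational model of~$K$, and torsion in the higher homology of $K$ corresponds to dependencies between the torsion classes of different subcomplexes. The relations contributed by different subcomplexes are kept apart in~\cite[Lemma~5.2]{g-i-p-s} by retractions, which are not available here. Their place is taken by a distributive law for torsion subgroups, Proposition~\ref{prop:distr}.

The distributive law is deduced from Theorem~\ref{thm:equations}, a statement about equations over a free product $G_1*G_2$ which is the main new ingredient. We follow Gerstenhaber and Rothaus~\cite{ge-ro62} in counting unitary solutions by a mapping degree. However, we count only the solutions that kill some prescribed subgroups, and we keep track of this count while a representation of $G_2$ is rotated against a representation of~$G_1$. At the two ends of the rotation the count reduces to a count of characters. As we recall it, a degree argument along a path of unitary solutions also appears in the recent counterexample to the Eilenberg--Ganea conjecture~\cite{open26}; no result of that preprint is used.

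Implication~\eqref{star} has further consequences. The group $H_3(RC'_K)$ is never finite and non-zero (Proposition~\ref{prop:flag}), and the bound of Theorem~\ref{mainthm} extends to groups acting on buildings (Proposition~\ref{prop:buildings}). The dimension of a Coxeter group corresponds to the regularity of a Stanley--Reisner ring~\cite{c-k-v19}, and in Proposition~\ref{prop:ideals} we bound the dependence on the characteristic for monomial ideals of small regularity or small projective dimension.

The method is specific to rational dimension two, where the torsion is visible in a fundamental group. The analogue of~\eqref{star} with $k\geqslant5$ is false, see Example~\ref{ex:sharp}, and we do not know whether $\vcd W$ is bounded in terms of $\vcd_\QQ W$ when $\vcd_\QQ W\geqslant3$.

\section{Preliminaries}

Simplicial complexes are finite and contain the empty simplex. Homology and cohomology have integer coefficients when no others are shown. A space is \emph{rationally acyclic} if it has the rational homology of a point; in particular, it is non-empty and connected.

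Let $K$ be a simplicial complex with vertex set~$[m]$. The \emph{full subcomplex} on $J\subseteq[m]$ and the \emph{link} of $I\in K$ are
\[
  K_J=\{P\in K\mid P\subseteq J\},\qquad
  \lk_K(I)=\{P\in K\mid P\cap I=\emptyset,\ P\cup I\in K\}.
\]
Thus $\lk_K(\emptyset)=K$. The \emph{real moment-angle complex} $\R_K$ consists of those $x\in[-1,1]^m$ for which $\{i\mid -1<x_i<1\}$ belongs to~$K$. For any coefficient group $\Lambda$ there is a decomposition
\begin{equation}\label{hochster}
  H_k(\R_K;\Lambda)\cong\bigoplus_{J\subseteq[m]}\widetilde H_{k-1}(K_J;\Lambda),
\end{equation}
see~\cite[\S4.5]{bu-pa15}. When $K$ is flag, it is the nerve of a right-angled Coxeter group~$RC_K$, and $\R_K$ is a classifying space for the commutator subgroup $RC'_K$~\cite[Corollary~3.4]{pa-ve16}.

The next lemma is known, compare~\cite{ka-me06,c-k-v19}. We include the short proof.

\begin{lemma}\label{lm:links}
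For a field~$\FF$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $H_i(K_J;\FF)=0$ for all $i\geqslant2$ and all $J\subseteq[m]$;
\item[(b)] $H_i(K_{[m]\setminus I};\FF)=0$ for all $i\geqslant2$ and all $I\in K$;
\item[(c)] $H_i(\lk_K(I);\FF)=0$ for all $i\geqslant2$ and all $I\in K$.
\end{itemize}
\end{lemma}

\begin{proof}
For $I\in K$ and $J\subseteq[m]\setminus I$, let $L(I,J)$ consist of the simplices of $\lk_K(I)$ disjoint from~$J$. Call the pair $(I,J)$ \emph{good} if $H_i(L(I,J);\FF)=0$ for all $i\geqslant2$. Let $v\notin I\cup J$. If $I\cup v\notin K$, then $L(I,J\cup v)=L(I,J)$. If $I\cup v\in K$, then $L(I,J)$ is obtained from $L(I,J\cup v)$ by attaching a cone over $L(I\cup v,J)$. In this case the exact sequence of the mapping cone shows that, if $(I,J)$ is good, then $(I\cup v,J)$ is good exactly when $(I,J\cup v)$ is.

Clearly (a) implies~(b). If (b) holds, then all pairs with $I\cup J\in K$ are good, by induction on~$|I|$, which gives~(c). If (c) holds, then all pairs are good, by induction on~$|J|$, which gives~(a).
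\end{proof}

Let $A_1,\ldots,A_m$ be non-empty subcomplexes of a CW-complex, and write $A_I=\bigcap_{i\in I}A_i$. The \emph{nerve} $K$ of this family consists of the sets $I$ with $A_I\ne\emptyset$. There is a Mayer--Vietoris spectral sequence
\begin{equation}\label{mv}
  E^1_{p,q}=\bigoplus_{I\in K,\ |I|=p+1}H_q(A_I;\Lambda)\ \Longrightarrow\
  H_{p+q}(A_1\cup\dots\cup A_m;\Lambda),
\end{equation}
see~\cite[\S VII.4]{brow82}. In particular, if all non-empty intersections are rationally acyclic, then the union has the rational homology of~$K$.

Now let $W$ be a Coxeter group with nerve $K$ and Davis complex~$\Sigma$. For a compact metric space~$Y$, the number $\dim_RY$ is the supremum of those $n$ for which $\check H^n(Y,Y';R)\ne0$ for some closed $Y'\subseteq Y$. We use the following facts.
\begin{itemize}
\item[(i)] The cohomology of $\Sigma$ with compact supports is given by
\begin{equation}\label{davis}
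  H^n_c(\Sigma)\cong\bigoplus_{w\in W}\widetilde H^{n-1}(K_{[m]\setminus I(w)}),
\end{equation}
where $I(w)$ is the set of $i$ such that $ws_i$ is shorter than~$w$. The sets $I(w)$ run through all the simplices of~$K$. See~\cite[\S8.5]{davi08}.
\item[(ii)] Let a torsion-free group $\Gamma$ act properly and cocompactly by isometries on a locally finite CAT(0) polyhedral complex~$\Phi$. Then $\dim\partial\Phi=\dim_\ZZ\partial\Phi$, and for $R=\ZZ$ or $\QQ$ we have
\begin{equation}\label{bm}
  \cd_R\Gamma=\max\{n\mid H^n_c(\Phi;R)\ne0\}=\dim_R\partial\Phi+1.
\end{equation}
This is the Bestvina--Mess formula, see~\cite{be-me91,best96,dran06}. It applies to a torsion-free subgroup of finite index in $W$ acting on~$\Sigma$.
\end{itemize}

\section{Equations over Free Products}

Let $G_1$ and $G_2$ be groups, and let $F(x_1,\ldots,x_k)$ be a free group. Consider a group
\begin{equation}\label{pres}
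  G=\bigl(G_1*G_2*F(x_1,\ldots,x_k)\bigr)\big/\langle\!\langle w_1,\ldots,w_k\rangle\!\rangle
\end{equation}
with as many relations as unknowns. Let $D=(d_{ij})$, where $d_{ij}$ is the exponent sum of $x_j$ in~$w_i$. Presentation~\eqref{pres} is \emph{non-singular} if $\det D\ne0$. We study such groups through their representations in~$U(2)$, beginning with two lemmas. The first is a special case of Weil's rigidity criterion~\cite{weil64}. Matrices are given the operator norm.

\begin{lemma}\label{lm:isolated}
Let $H$ be a group generated by $h_1,\ldots,h_n$ whose abelianisation is finite. There is $\varepsilon>0$ such that every homomorphism $\rho\colon H\to U(2)$ with $\|\rho(h_i)-1\|<\varepsilon$ for all $i$ is trivial.
\end{lemma}

\begin{proof}
Otherwise there are homomorphisms $\rho_\nu$ for which the numbers $\varepsilon_\nu=\max_i\|\rho_\nu(h_i)-1\|$ are positive and tend to~$0$. Put $c_\nu(h)=(\rho_\nu(h)-1)/\varepsilon_\nu$. Then $\|c_\nu(h)\|$ is at most the word length of~$h$, and
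\[
  c_\nu(gh)=c_\nu(g)+c_\nu(h)+\varepsilon_\nu c_\nu(g)c_\nu(h).
\]
A subsequence of $c_\nu$ converges pointwise to a homomorphism $c$ from $H$ to the additive group of complex $2\times2$ matrices, with $\max_i\|c(h_i)\|=1$. This is impossible, as the abelianisation of $H$ is finite.
\end{proof}

We recall the local degree. Let $M$ be a closed connected oriented $n$-manifold with a point~$e$. Let $f\colon P\to M$ be a map from a compact manifold, possibly with boundary, and let $Z$ be an open and closed subset of~$f^{-1}(e)$. Then $V=P\setminus(f^{-1}(e)\setminus Z)$ is an open neighbourhood of~$Z$. Denote by $\xi(f,Z)$ the image of the orientation class under
\begin{equation}\label{xi}
  H^n(M,M\setminus e)\xrightarrow{\ f^*\ }H^n(V,V\setminus Z)\cong H^n(P,P\setminus Z)\longrightarrow H^n(P).
\end{equation}
For $P=M$, set $\deg(f,Z)=\langle\xi(f,Z),[M]\rangle$. If $f$ is an orientation-preserving covering, this is the number of points of~$Z$. For $P=M\times[a,b]$, let $f_t$ and $Z_t$ be the slices of $f$ and $Z$ at~$t$. Then $\xi(f,Z)$ restricts to $\xi(f_t,Z_t)$, so $\deg(f_t,Z_t)$ does not depend on~$t$.

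From now on $M=U(2)^k$, the point $e$ is the identity, and $M_0\subset M$ is the torus of $k$-tuples of diagonal matrices. Let $z\in S^1$ act on $M$ by simultaneous conjugation by $\diag(z,1)$. The fixed point set is~$M_0$.

\begin{lemma}\label{lm:localisation}
Let $f\colon M\to M$ be an $S^1$-equivariant map, and let $Z$ be an open and closed subset of~$f^{-1}(e)$. Then
\[
  \deg(f,Z)=\deg(f|_{M_0},Z\cap M_0),
\]
where $f|_{M_0}$ is regarded as a map $M_0\to M_0$.
\end{lemma}

\begin{proof}
As a representation of~$S^1$, the tangent space $T_eM$ is $T_eM_0\oplus\CC^k$, with the scalar action on~$\CC^k$. Orient~$M_0$, and orient $M$ accordingly. Left translations by elements of $M_0$ commute with the action, so the normal bundle of $M_0$ is equivariantly isomorphic to $M_0\times\CC^k$. Its equivariant Euler class is~$u^k$, where $H^*(BS^1)=\ZZ[u]$.

The set $Z$ is invariant because $S^1$ is connected. Hence~\eqref{xi} makes sense in equivariant cohomology. Apply it to the equivariant Thom class $\tau\in H^{4k}_{S^1}(M,M\setminus e)$ of~$T_eM$. We obtain a class $\widehat\xi\in H^{4k}_{S^1}(M)$ which lifts $\xi(f,Z)$. The restriction of $\tau$ to $(M_0,M_0\setminus e)$ is $u^k$ times the orientation class of~$M_0$. By naturality,
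\[
  \widehat\xi\,|_{M_0}=u^k\,\xi(f|_{M_0},Z\cap M_0)\quad\text{in}\quad H^*_{S^1}(M_0)=H^*(M_0)[u].
\]
The localisation formula of Atiyah--Bott and Berline--Vergne~\cite[\S3]{at-bo84} states that the integral of an equivariant class over $M$ equals the integral over the fixed point set of its restriction divided by the Euler class of the normal bundle. Therefore
\[
  \deg(f,Z)=\int_M\widehat\xi=\int_{M_0}\frac{\widehat\xi\,|_{M_0}}{u^k}=\deg(f|_{M_0},Z\cap M_0).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:equations}
Let $G$ have a non-singular presentation~\eqref{pres}. Let $N$ be the normal closure in $G$ of finitely many subgroups, each of which is finitely generated and has finite abelianisation. Then the images of $G_1$ and $G_2$ in the abelianisation of $G/N$ intersect trivially.
\end{theorem}

\begin{proof}
Adding an unknown $x$ together with the relation~$x$, we may assume that $k\geqslant1$. Let $\chi\colon G\to U(1)$ be a character which is trivial on~$N$. We claim that there is a character $\alpha\colon G\to U(1)$ such that
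\begin{equation}\label{alpha}
  \alpha|_N=1,\qquad\alpha|_{G_1}=\chi|_{G_1},\qquad\alpha|_{G_2}=1.
\end{equation}
The claim implies the theorem. Indeed, if an element $g$ of the abelianisation of $G/N$ lies in the images of both $G_1$ and~$G_2$, then $\chi(g)=\alpha(g)=1$. As $\chi$ is arbitrary, $g$ is trivial.

For $t\in[0,\pi/2]$, let $R_t\in SO(2)$ be the rotation through the angle~$t$. Define $\varphi_t\colon G_1*G_2\to U(2)$ by
\[
  \varphi_t(g)=
  \begin{cases}
    \diag(\chi(g),1)&\text{if }g\in G_1,\\
    R_t\,\diag(\chi(g),1)\,R_t^{-1}&\text{if }g\in G_2.
  \end{cases}
\]
Given $y=(y_1,\ldots,y_k)\in M$, evaluate the words $w_1,\ldots,w_k$ by substituting $y_j$ for $x_j$ and applying $\varphi_t$ to the coefficients. This defines a continuous map
\[
  f\colon M\times[0,\pi/2]\longrightarrow M.
\]
A point $(y,t)$ lies in $f^{-1}(e)$ exactly when $\varphi_t$ extends to a homomorphism $\rho_{y,t}\colon G\to U(2)$ with $x_j\mapsto y_j$. Let $Z\subseteq f^{-1}(e)$ be the set of points for which $\rho_{y,t}$ is trivial on~$N$. For each $g\in G$, the matrix $\rho_{y,t}(g)$ depends continuously on $(y,t)$. Hence $Z$ is closed. It is also open in~$f^{-1}(e)$, by Lemma~\ref{lm:isolated} applied to each of the subgroups which normally generate~$N$. It follows that
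\begin{equation}\label{degrees}
  \deg(f_0,Z_0)=\deg(f_{\pi/2},Z_{\pi/2}).
\end{equation}

Let $t=0$ or $t=\pi/2$. Then $\varphi_t$ takes values in diagonal matrices, so $f_t$ is $S^1$-equivariant. If $y_j=\diag(z_j,z'_j)$ for all~$j$, then the $i$th component of $f_t(y)$ is
\[
  \diag\Bigl(c_i\prod_jz_j^{\,d_{ij}},\ c'_i\prod_j(z'_j)^{d_{ij}}\Bigr)
\]
for some constants $c_i,c'_i\in U(1)$. Thus $f_t|_{M_0}$ is a covering whose Jacobian in angular coordinates is $(\det D)^2>0$. Lemma~\ref{lm:localisation} now gives
\[
  \deg(f_t,Z_t)=|Z_t\cap M_0|\qquad\text{for }t=0,\ \pi/2.
\]

The homomorphism $\diag(\chi,1)\colon G\to U(2)$ provides a point of $Z_0\cap M_0$. By~\eqref{degrees}, the set $Z_{\pi/2}\cap M_0$ is also non-empty. A point of it is a homomorphism $\diag(\alpha,\beta)\colon G\to U(2)$ which is trivial on $N$ and extends~$\varphi_{\pi/2}$. Since $\varphi_{\pi/2}$ equals $\diag(\chi,1)$ on $G_1$ and $\diag(1,\chi)$ on~$G_2$, the character $\alpha$ satisfies~\eqref{alpha}.
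\end{proof}

For $G=G_1*G_2$, Theorem~\ref{thm:equations} also follows from the Kurosh subgroup theorem. The next example shows the role of the hypotheses.

\begin{example}
Let $G_1$ and $G_2$ have order~$2$, with generators $a$ and~$b$, and let $N$ be generated by~$ab$. For both $G=G_1*G_2$ and $G=G_1\times G_2$, the groups $G_1$ and $G_2$ have the same non-trivial image in $G/N\cong\ZZ/2$. In the first case $\langle ab\rangle$ has infinite abelianisation. In the second case it is finite, but there is one more relation than there are unknowns.
\end{example}

\section{Torsion in Real Moment-Angle Complexes}

\begin{theorem}\label{thm:rk}
Let $K$ be a simplicial complex on~$[m]$. The following conditions are equivalent:
\begin{itemize}
\item[(a)] $H_k(\R_K;\QQ)=0$ for all $k\geqslant3$;
\item[(b)] $K$ is the nerve of a family of subcomplexes $A_1,\ldots,A_m$ of a finite rationally acyclic CW-complex $X$ of dimension at most~$2$, such that $A_I$ is rationally acyclic for every non-empty $I\in K$;
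\item[(c)] $H_k(\R_K;\ZZ)=0$ for all $k\geqslant3$.
\end{itemize}
\end{theorem}

The substance of the theorem is the implication (b)~$\Rightarrow$~(c), for which we need some preparation. Fix a finite rationally acyclic CW-complex $X$ of dimension at most~$2$. For a subcomplex $A\subseteq X$, put
\[
  T(A)=H_2(A;\QQ/\ZZ).
\]
As there are no $3$-cells, $T(A)$ is the group of cellular $2$-cycles of $X$ with coefficients in $\QQ/\ZZ$ that are supported in~$A$. In particular, it is a subgroup of~$T(X)$. If $A$ is rationally acyclic, the coefficient sequence of $\ZZ\to\QQ\to\QQ/\ZZ$ gives
\begin{equation}\label{bockstein}
  T(A)\cong H_1(A)\quad\text{and}\quad H_1(A;\QQ/\ZZ)=0,
\end{equation}
and the isomorphism commutes with inclusions.

\begin{proposition}\label{prop:distr}
Let $A,B_1,\ldots,B_n$ be subcomplexes of~$X$. Suppose that each of $A$, $B_j$ and $A\cap B_j$ is empty or rationally acyclic. Then
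\[
  T(A)\cap\sum_{j=1}^nT(B_j)=\sum_{j=1}^nT(A\cap B_j).
\]
\end{proposition}

\begin{proof}
The right hand side is contained in the left hand side. We prove the reverse inclusion by induction on~$n$, the case $n=0$ being trivial. We may assume that $A$ and all $B_j$ are non-empty. Put $B=B_n$ and $S=\sum_{j<n}T(B_j)$. It suffices to show that
\begin{equation}\label{step}
  T(A)\cap\bigl(T(B)+S\bigr)\subseteq T(A\cap B)+S.
\end{equation}
Indeed, suppose that $x\in T(A)$ is written as $x=y+x'$ with $y\in T(A\cap B)$ and $x'\in S$. Then $x'\in T(A)\cap S$, and the inductive hypothesis applies to~$x'$.

If $A\cap B$ is non-empty, let $Y=A\cap B$. Otherwise, let $Y$ be a shortest edge path in $X$ from $A$ to~$B$; this is an arc which meets $A\cup B$ only at its endpoints. In both cases $Y$ is rationally acyclic and $T(Y)=T(A\cap B)$. Let $\overline X=X/Y$, and let $\overline A=A/(A\cap Y)$ and $\overline B=B/(B\cap Y)$ be the images of $A$ and~$B$. These three complexes are rationally acyclic, and $\overline A\cap\overline B$ is a single vertex, which we take as the basepoint.

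Choose maximal trees in $\overline A$ and~$\overline B$, and extend their union to a maximal tree $\Theta$ of~$\overline X$. The subcomplex $C=\overline A\cup\overline B\cup\Theta$ deformation retracts onto $\overline A\vee\overline B$. By the van Kampen theorem, $G=\pi_1(\overline X)$ is obtained from $\pi_1(\overline A)*\pi_1(\overline B)$ by adding an unknown for each edge outside $C$ and a relation for each $2$-cell outside~$C$. The matrix of exponent sums is the matrix of the cellular differential
\[
  C_2(\overline X,C)\longrightarrow C_1(\overline X,C).
\]
The pair $(\overline X,C)$ has no other chain groups, and $H_*(\overline X,C;\QQ)=0$. The matrix is therefore square with non-zero determinant. Thus $G$ has a non-singular presentation~\eqref{pres} with $G_1=\pi_1(\overline A)$ and $G_2=\pi_1(\overline B)$.

For $j<n$, the image of $\pi_1(B_j)$ in $G$ is defined up to conjugacy. It is finitely generated, and its abelianisation is a quotient of the finite group~$H_1(B_j)$. Let $N$ be the normal closure of these images. Since $Y$ is connected, $H_1(\overline X)$ is the cokernel of $H_1(Y)\to H_1(X)$. By~\eqref{bockstein}, the abelianisation of $G/N$ is
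\[
  T(X)\big/\bigl(T(A\cap B)+S\bigr).
\]
An element of the left hand side of~\eqref{step} maps to an element of this quotient lying in the images of both $G_1$ and~$G_2$. It maps to zero by Theorem~\ref{thm:equations}, which proves~\eqref{step}.
\end{proof}

For subcomplexes $B_1,\ldots,B_n$ of~$X$, let $\mathcal C(B_1,\ldots,B_n)$ be the chain complex with
\[
  \mathcal C_p=\bigoplus_{j_0<\dots<j_p}T(B_{j_0}\cap\dots\cap B_{j_p}),\qquad p\geqslant0,
\]
whose differential is the alternating sum of the inclusions.

\begin{lemma}\label{lm:exact}
Suppose that every intersection of one or more of $B_1,\ldots,B_n$ is empty or rationally acyclic. Then $\mathcal C(B_1,\ldots,B_n)$ has no homology in positive degrees, and summation identifies its homology in degree $0$ with the subgroup $\sum_jT(B_j)$ of~$T(X)$.
\end{lemma}

\begin{proof}
We use induction on~$n$, the case $n=1$ being trivial. Write $\mathcal C=\mathcal C(B_1,\ldots,B_n)$. It contains the subcomplex $\mathcal C(B_1,\ldots,B_{n-1})\oplus T(B_n)$, where $T(B_n)$ lies in degree~$0$. The quotient is $\mathcal C(B_1\cap B_n,\ldots,B_{n-1}\cap B_n)$ with degrees raised by one. Applying the inductive hypothesis to both families, we obtain $H_p(\mathcal C)=0$ for $p\geqslant2$, and $H_1(\mathcal C)$ and $H_0(\mathcal C)$ are the kernel and cokernel of
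\[
  \sum_{j<n}T(B_j\cap B_n)\longrightarrow\Bigl(\sum_{j<n}T(B_j)\Bigr)\oplus T(B_n),\qquad x\mapsto(-x,x).
\]
This map is injective. By Proposition~\ref{prop:distr}, its source is the intersection of the two summands of its target, taken in~$T(X)$. Its cokernel is therefore their sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rk}]
(a) $\Rightarrow$ (b). This is Bestvina's construction~\cite{best93}. By~\eqref{hochster} and Lemma~\ref{lm:links}, we have $H_2(\lk_K(I);\QQ)=0$ for all $I\in K$. We build a CW-complex whose cells have dimension at most $2$ and are labelled by simplices of~$K$. Denote by $A_I$ the union of the cells whose label contains~$I$. The cells with label $I$ are attached by downward induction on~$|I|$, so that $A_I$ is a rationally acyclic subcomplex for each $I\in K$.

If $I$ is a maximal simplex, let $A_I$ be a new vertex with label~$I$. Otherwise, let $B$ be the union of the complexes $A_{I\cup v}$, where $v$ runs over the vertices of $\lk_K(I)$. The intersection of the $A_{I\cup v}$ with $v\in P$ is~$A_{I\cup P}$. It is rationally acyclic if $P$ is a non-empty simplex of~$\lk_K(I)$, and it is empty if $P\notin\lk_K(I)$. By~\eqref{mv},
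\[
  H_2(B;\QQ)\cong H_2(\lk_K(I);\QQ)=0.
\]
If $B$ has $b$ components, join them by $b-1$ edges. Then attach $2$-cells along edge loops which form a basis of the first rational homology group. Give all the new cells the label~$I$. The resulting complex $A_I$ is rationally acyclic.

The last step produces $X=A_\emptyset$, and the subcomplexes $A_i=A_{\{i\}}$ satisfy~(b).

\smallskip

(b) $\Rightarrow$ (c). By~\eqref{hochster}, we must show that $H_i(K_J)=0$ for $i\geqslant2$ and $\emptyset\ne J\subseteq[m]$. The complex $K_J$ is the nerve of the family of $A_j$ with $j\in J$. Let $U$ be the union of this family. Since $X$ has no $3$-cells, $H_2(U;\QQ)$ embeds in $H_2(X;\QQ)=0$. Hence
\begin{equation}\label{rational}
  H_i(K_J;\QQ)\cong H_i(U;\QQ)=0\quad\text{for }i\geqslant2.
\end{equation}

Consider spectral sequence~\eqref{mv} for this family with $\Lambda=\QQ/\ZZ$. By~\eqref{bockstein}, its first page is concentrated in the rows $q=0$ and $q=2$. The row $q=0$ is the simplicial chain complex of~$K_J$, and the row $q=2$ is the complex of Lemma~\ref{lm:exact}. The only groups on the second page that can be non-zero are therefore
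\[
  E^2_{p,0}=H_p(K_J;\QQ/\ZZ)\quad\text{and}\quad E^2_{0,2}=\sum_{j\in J}T(A_j).
\]
The one remaining differential is $d^3\colon E^3_{3,0}\to E^3_{0,2}$. Its image is the kernel of the edge homomorphism $E^2_{0,2}\to H_2(U;\QQ/\ZZ)$. This homomorphism is the inclusion of $\sum_{j\in J}T(A_j)$ in~$T(U)$, so $d^3=0$. Thus
\[
  H_p(K_J;\QQ/\ZZ)\cong H_p(U;\QQ/\ZZ)=0\quad\text{for }p\geqslant3.
\]
Together with~\eqref{rational}, the exact sequence
\[
  H_{i+1}(K_J;\QQ/\ZZ)\longrightarrow H_i(K_J)\longrightarrow H_i(K_J;\QQ)
\]
gives $H_i(K_J)=0$ for $i\geqslant2$.

\smallskip

(c) $\Rightarrow$ (a). Tensor with~$\QQ$.
\end{proof}

The distributive law fails for arbitrary subcomplexes of a rationally acyclic $2$-complex.

\begin{example}
Let $X$ consist of three M\"obius bands $P_1,P_2,P_3$ and a disc~$\Delta$, glued along their common boundary circle. Then $X$ is rationally acyclic, and $T(X)\cong(\ZZ/2)^3$ has a basis $e_1,e_2,e_3$ given by the projective planes $P_i\cup\Delta$. For the Klein bottle $P_i\cup P_j$, the group $T(P_i\cup P_j)$ is generated by $e_i+e_j$. Each of these three groups lies in the sum of the other two, although two of the Klein bottles meet in a M\"obius band, on which $T$ vanishes. Adding $\Delta$ to each Klein bottle makes it rationally acyclic. The three groups then become the coordinate planes of~$(\ZZ/2)^3$, in agreement with Proposition~\ref{prop:distr}.
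\end{example}

\section{Coxeter Groups and Monomial Ideals}

\begin{theorem}\label{thm:coxeter}
Let $W$ be a finitely generated Coxeter group with nerve~$K$. The following conditions are equivalent:
\begin{itemize}
\item[(a)] $\dim_\QQ\partial W\leqslant1$;
\item[(b)] $\vcd_\QQ W\leqslant2$;
\item[(c)] $H_k(\R_K)=0$ for all $k\geqslant3$.
\end{itemize}
Under these conditions $\vcd W\leqslant3$ and $\dim\partial W\leqslant2$, with equality if and only if $H_2(\R_K)$ has non-zero torsion.
\end{theorem}

\begin{proof}
(a) $\Leftrightarrow$ (b). This is formula~\eqref{bm}.

\smallskip

(b) $\Leftrightarrow$ (c). We have $H^n_c(\Sigma;\QQ)=H^n_c(\Sigma)\otimes\QQ$. By~\eqref{davis} and~\eqref{bm}, condition (b) holds exactly when $H_i(K_{[m]\setminus I};\QQ)=0$ for all $i\geqslant2$ and $I\in K$. By Lemma~\ref{lm:links} and~\eqref{hochster}, this says that $H_k(\R_K;\QQ)=0$ for all $k\geqslant3$. Now apply Theorem~\ref{thm:rk}.

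\smallskip

Suppose that (c) holds, so that $H_i(K_J)=0$ for all $i\geqslant2$ and all~$J$. By the universal coefficient theorem, $H^i(K_J)=0$ for $i\geqslant3$, and $H^2(K_J)$ is isomorphic to the torsion subgroup of~$H_1(K_J)$. Formula~\eqref{davis} gives $H^n_c(\Sigma)=0$ for $n\geqslant4$, and hence
\[
  \dim\partial W+1=\vcd W\leqslant3.
\]
Equality holds if and only if $H_1(K_{[m]\setminus I})$ has $p$-torsion for some $I\in K$ and some prime~$p$. For every $J$ we have $H_i(K_J;\FF_p)=0$ for $i\geqslant3$, while $H_2(K_J;\FF_p)\ne0$ exactly when $H_1(K_J)$ has $p$-torsion. By Lemma~\ref{lm:links} with $\FF=\FF_p$, such torsion occurs for some $J=[m]\setminus I$ with $I\in K$ if and only if it occurs for some $J\subseteq[m]$. By~\eqref{hochster}, the latter means that $H_2(\R_K)$ has $p$-torsion.
\end{proof}

For right-angled groups it is enough to test a single homology group.

\begin{proposition}\label{prop:flag}
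Let $K$ be a flag complex. If $H_3(RC'_K)$ is finite, then $H_k(RC'_K)=0$ for all $k\geqslant3$, and $\cd RC'_K\leqslant3$.
\end{proposition}

\begin{proof}
Since $H_*(RC'_K)=H_*(\R_K)$, the hypothesis gives $H_2(K_J;\QQ)=0$ for all~$J$. For $v\in J$, the link of $v$ in $K_J$ is a full subcomplex $K_{J'}$ with $J'\subseteq J\setminus v$, because $K$ is flag. The exact sequences
\[
  H_i(K_{J\setminus v};\QQ)\longrightarrow H_i(K_J;\QQ)\longrightarrow H_{i-1}(K_{J'};\QQ),\qquad i\geqslant3,
\]
show by induction on $|J|$ that $H_i(K_J;\QQ)=0$ for all $i\geqslant2$. Theorems~\ref{thm:rk} and~\ref{thm:coxeter} now apply, as $RC'_K$ is a torsion-free subgroup of finite index in~$RC_K$.
\end{proof}

The first two of the following examples are well known, and they complete the proof of Theorem~\ref{mainthm}.

\begin{example}\label{ex:sharp}\

\noindent\textbf{1.} Let $K$ be the boundary of a pentagon. Then $RC_K$ is the reflection group of a right-angled hyperbolic pentagon. Its boundary is a circle, which gives the case $n=1$ of Theorem~\ref{mainthm}.

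\smallskip

\noindent\textbf{2.} Let $L$ be a flag triangulation of~$\mathbb RP^2$, as in~\cite{be-me91}, and let $W=RC_L$. No subcomplex of $L$ has integral homology above degree~$1$, and $H_1(L)=\ZZ/2$. By Theorem~\ref{thm:coxeter}, we have $\dim\partial W=2$ and $\dim_\QQ\partial W\leqslant1$. Deleting a vertex from $L$ leaves a complex homotopy equivalent to a circle, so $\dim_\QQ\partial W=1$ by~\eqref{davis} and~\eqref{bm}. This gives the case $n=2$.

\smallskip

\noindent\textbf{3.} Let $K=L*L$, with $L$ as above. Proper subcomplexes of $L$ have free homology, concentrated in degrees at most~$1$. By the K\"unneth formula for joins, the only full subcomplex of $K$ with homology above degree $3$ is $K$ itself, where $H_4(K)=\mathrm{Tor}(\ZZ/2,\ZZ/2)$. Hence $H_5(\R_K)=\ZZ/2$ and $H_k(\R_K)=0$ for $k\geqslant6$. Thus $3$ cannot be replaced by $5$ in~\eqref{star} or in Proposition~\ref{prop:flag}.
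\end{example}

The Davis complex is the simplest example of the Davis realisation of a building, see~\cite[Chapter~18]{davi08}. The bound extends to this setting.

\begin{proposition}\label{prop:buildings}
Let a torsion-free group $\Gamma$ act properly and cocompactly by isometries on the Davis realisation $\Phi$ of a locally finite building of finite rank. If $\cd_\QQ\Gamma\leqslant2$, then $\cd\Gamma\leqslant3$.
\end{proposition}

\begin{proof}
Let $W$ be the Coxeter group of the building, and let $K$ be its nerve. The space $\Phi$ is CAT(0), and an apartment is an isometrically embedded copy of~$\Sigma$. Hence $\partial W$ is a closed subspace of~$\partial\Phi$, and $\dim_\QQ\partial W\leqslant\dim_\QQ\partial\Phi\leqslant1$ by~\eqref{bm}. By the main theorem of~\cite{d-d-j-m-o}, the group $H^n_c(\Phi)$ is a direct sum of copies of the groups $\widetilde H^{n-1}(K_{[m]\setminus I})$ with $I\in K$. These vanish for $n\geqslant4$ by Theorem~\ref{thm:coxeter}, so $\cd\Gamma\leqslant3$.
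\end{proof}

Finally, fix a non-empty set of non-constant monomials in $v_1,\ldots,v_m$. For a field~$\FF$, let $Q_\FF$ be the quotient of $\FF[v_1,\ldots,v_m]$ by the ideal they generate. We write $\reg Q_\FF$ and $\pd Q_\FF$ for its Castelnuovo--Mumford regularity and its projective dimension over the polynomial ring.

\begin{proposition}\label{prop:ideals}
The following statements hold for every field~$\FF$:
\begin{itemize}
\item[(a)] if $\reg Q_\QQ\leqslant2$, then $\reg Q_\FF\leqslant3$;
\item[(b)] if $\pd Q_\QQ\leqslant3$, then $\pd Q_\FF\leqslant4$.
\end{itemize}
\end{proposition}

\begin{proof}
Polarisation does not depend on the field and preserves graded Betti numbers~\cite[\S1.6]{he-hi11}, so we may assume that the monomials are squarefree.

(a) Discarding the variables that lie in the ideal does not change the regularity. Then $Q_\FF$ is the Stanley--Reisner ring of a simplicial complex~$K$, and Hochster's formula~\cite[\S8.1]{he-hi11} gives
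\[
  \reg Q_\FF=\max\{i+1\mid\widetilde H_i(K_J;\FF)\ne0\text{ for some }J\}.
\]
If $\reg Q_\QQ\leqslant2$, then $H_i(K_J)=0$ for all $i\geqslant2$ and all~$J$, by~\eqref{hochster} and Theorem~\ref{thm:rk}. Hence $H_i(K_J;\FF)=0$ for $i\geqslant3$.

(b) Let $Q^\vee_\FF$ be the quotient by the Alexander dual ideal, whose generators do not depend on~$\FF$. Terai's formula~\cite[\S8.1]{he-hi11} states that $\pd Q_\FF=\reg Q^\vee_\FF+1$. Apply (a) to~$Q^\vee_\FF$.
\end{proof}

In particular, if $Q_\QQ$ is Cohen--Macaulay of codimension~$3$, then the depth of $Q_\FF$ is at least $\dim Q_\FF-1$ for every field~$\FF$. Both bounds in Proposition~\ref{prop:ideals} are attained in characteristic $2$ by Reisner's example~\cite{reis76}, the Stanley--Reisner ring of the six-vertex triangulation of~$\mathbb RP^2$.

\end{document}
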